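\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbD}{\mathbb D}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\mass}{\mathfrak m}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\begin{document}

\title{Fefferman's multiplier theorem on the polydisc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider non-negative sequences $\lambda(n)$, $n\in\bbZ_+^d$. For every $d$, we show that the inequality $\sum\lambda(n)\abs{\wh f(n)}\le C\norm f_1$ holds on the Hardy space $H^1(\bbD^d)$ if and only if the sums of $\lambda$ over the boxes of a rectangular lattice are square summable, uniformly in the lattice. For $d=1$ this is a theorem of C.~Fefferman. The same condition is equivalent to the boundedness of the Hankel matrix $\{\lambda(m+n)\}$. The proof combines multi-parameter martingale estimates with the additive structure of level sets of positive definite functions.
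\end{abstract}

\maketitle

\section{Introduction}

\subsection{Basic notions}

Let $\bbT=\bbR/\bbZ$. The Hardy space $H^1=H^1(\bbD^d)$ consists of the functions in $L^1(\bbT^d)$ whose Fourier coefficients vanish outside $\bbZ_+^d$. A sequence $\lambda:\bbZ_+^d\to[0,\infty)$ is a \emph{multiplier from $H^1$ to $\ell^1$} if
\begin{equation}
\sum_n\lambda(n)\abs{\wh f(n)}\le C\norm f_1,\qquad f\in H^1.
\label{a1}
\end{equation}
The same sequence formally defines the \emph{Hankel operator}
$$
(\Gamma(\lambda)x)(m)=\sum_n\lambda(m+n)x(n)
$$
in $\ell^2(\bbZ_+^d)$. For $N,r\in\bbN^d$, where $\bbN=\{1,2,\dots\}$, let $I(N,r)$ be the box of all $n$ with $r_kN_k\le n_k+1<(r_k+1)N_k$ for $k=1,\dots,d$. Put
\begin{equation}
[\lambda]^2=\sup_{N\in\bbN^d}\sum_{r\in\bbN^d}\Bigl(\sum_{n\in I(N,r)}\lambda(n)\Bigr)^2.
\label{a2}
\end{equation}

\subsection{The problem}

For $d=1$, C.~Fefferman proved that \eqref{a1} is equivalent to $[\lambda]<\infty$. A proof was published by Sledd and Stegenga \cite{SS}, who also treated the one-parameter space $H^1(\bbR^d)$; see \cite{Bonsall} for the formulation in terms of Hankel matrices. Rzeszut \cite{Rz} has extended the theorem to Hardy martingales, which again involve a one-parameter filtration.

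\medskip\noindent
\textbf{Problem:} \emph{Does $[\lambda]<\infty$ imply \eqref{a1} for $d\ge2$?}
\medskip

Two special cases are classical.

(i) For $\lambda(n)=\prod_k(n_k+1)^{-1}$, estimate \eqref{a1} is Hardy's inequality, applied in each variable.

(ii) If $\lambda\in\ell^2$ has boundedly many non-zero terms in each product of dyadic intervals $[2^j,2^{j+1})$, then \eqref{a1} is Oberlin's version \cite{Ob} of Paley's inequality. See also \cite{Paw} for multipliers on product Hardy spaces.

On the other hand, the proofs for $d=1$ do not extend. They rest on testing the BMO norm on intervals, or on Nehari's theorem. For $d\ge2$ the dual of $H^1$ is described by a Carleson condition on all open sets \cite{CF}, and Carleson's example \cite{Car} shows that rectangles are not enough. Nehari's theorem has recently been shown to fail as well \cite{LPR}. We have not found a solution of the problem in the literature for any $d\ge2$.

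In this paper we show that \emph{the answer is positive in every dimension}.

\subsection{Discussion}

We deduce the result from a Carleson embedding theorem for positive definite weights. Let $K$ be the best constant in that theorem when only finitely many scales are allowed. We prove that $K\le CK^{1-c}$. A $T^*T$ argument reduces this to an $L^2$ estimate for the sum $F$ of the weights. We split $F$ into dyadic frequency blocks and treat separately the sets where the blocks have a given size.

These sets have large additive energy, for the same reason as the large spectrum of a set does. By a theorem of Sanders \cite{Sa}, they are mostly covered by progressions of low rank. As the scale decreases, such a progression can alternate only a few times between being spread out and being concentrated. This property replaces the stopping time arguments that are missing in several parameters. It depends on the arithmetic of the torus: a finite subgroup of $\bbT^d$ has at most $d$ generators.

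Two other borrowed ideas are the sub-Gaussian comparison of a martingale with its square function \cite{CWW,Pip}, and sampling with shared random numbers, as in min-wise hashing \cite{Br}.

\subsection{Dyadic rectangles}\label{sec.dy}

Vectors are compared coordinatewise, and $\vee$, $\wedge$ denote the coordinatewise maximum (the \emph{join}) and minimum. We write $\abs v=\sum_kv_k$ and $v+1=(v_k+1)_k$.

A \emph{grid} is any translate of the standard dyadic grid on $\bbT^d$. A \emph{rectangle of shape $v$}, where $v\in\bbZ^d$ and $v_k\ge-1$, is a product of arcs of the grid of lengths $\min(1,2^{-v_k})$. Let $E_v$ be the averaging over these rectangles. A function is \emph{$v$-measurable} if it is constant on each of them. In one variable, put $D_r=E_{r+1}-E_r$ for $r\ge0$ and $D_{-1}=E_0$. Let $D_v$ be the tensor product of these operators, and let $D^W_y$ be the product taken only over the coordinates in $W\subset\{1,\dots,d\}$. Then $g=\sum_vD_vg$, and $\abs{D_vg}$ is $v$-measurable and bounded by $E_v\abs g$. Set
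$$
S_Wg=\Bigl(\sum_y\abs{D^W_yg}^2\Bigr)^{1/2},\qquad g^*=\sup_v\abs{E_vg},
$$
and let $M$ be the strong maximal operator.

The following facts are obtained by iterating their one-dimensional versions. For $1<p,q<\infty$, the operator $S_W$ is bounded on $L^p$, and $M$ is bounded on $L^p$ and on $L^p(\ell^q)$. By duality,
\begin{equation}
\Bigl\|\sum_iE_{v^i}g_i\Bigr\|_p\le C_p\Bigl\|\sum_ig_i\Bigr\|_p,\qquad g_i\ge0,\quad 1\le p<\infty.
\label{a3}
\end{equation}
If $h=\sum_v\chi_vD_vg$, where each $\chi_v$ is the indicator of a $v$-measurable set, then
\begin{equation}
\norm{h^*}_p\le C(p-1)^{-C}\norm g_p,\qquad 1<p\le6.
\label{a4}
\end{equation}
We also need the Solyanik estimate of Hagelstein and Parissis \cite{HP}. If $O$ is a union of rectangles $R$ with $\abs{R\setminus Z}\le\eta\abs R$, and $\eta$ is small, then
\begin{equation}
\abs{O\setminus Z}\le C\eta^{1/d}\abs Z.
\label{a5}
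\end{equation}

\subsection{Plan of the paper}

Section~\ref{sec.main} contains the statements. In Section~\ref{sec.red} they are reduced to one estimate, Theorem~\ref{thm.level}. The structure of the level sets is described in Section~\ref{sec.str}. Sections~\ref{sec.dec} and~\ref{sec.sum} draw two consequences from it, and Section~\ref{sec.end} completes the proof.

Positive constants $C$, $c$, and those implied by $\lesssim$ and $O(\cdot)$, depend only on $d$ and on fixed Lebesgue exponents.

\section{Main results}\label{sec.main}

\subsection{Multipliers and Hankel operators}

\begin{theorem}\label{thm.main}
Let $d\ge1$ and $\lambda:\bbZ_+^d\to[0,\infty)$. The following are equivalent:
\begin{enumerate}
\item[(i)] $[\lambda]<\infty$;
\item[(ii)] $\lambda$ is a multiplier from $H^1(\bbD^d)$ to $\ell^1$;
\item[(iii)] $\Gamma(\lambda)$ is bounded on $\ell^2(\bbZ_+^d)$.
\end{enumerate}
The quantities $[\lambda]$, $\norm{\Gamma(\lambda)}$ and the best constant in \eqref{a1} are comparable, with constants depending only on $d$.
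\end{theorem}

The substantial implication is (i)$\Rightarrow$(ii). The other two are proved as for $d=1$.

\begin{proof}[Proof of {\rm(ii)$\Rightarrow$(iii)$\Rightarrow$(i)}]
The first implication follows by applying \eqref{a1} to a product of two $H^2$ functions. For the second, let $x$ be the indicator of $B=\prod_k[0,N_k)$ and let $I=I(N,r)$. Then $I-B\subset\bbZ_+^d$, and
$$
\#B\sum_{n\in I}\lambda(n)\le\sum_{m\in I-B}(\Gamma(\lambda)x)(m)\le(2^d\#B)^{1/2}\norm{\Gamma(\lambda)x}_{\ell^2(I-B)}.
$$
Each point lies in at most $2^d$ of the sets $I-B$. Squaring and summing over $r$ gives $[\lambda]\le2^d\norm{\Gamma(\lambda)}$.
\end{proof}

\begin{remark}
By the Hahn--Banach theorem, Theorem~\ref{thm.main} has the following dual form. If a complex sequence $h$ satisfies $\abs h\le\lambda$, then there is a function $\varphi$ with $\wh\varphi=h$ on $\bbZ_+^d$ and $\norm\varphi_\infty\lesssim[\lambda]$. In particular, every bounded Hankel matrix with non-negative entries has a bounded symbol.
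\end{remark}

\subsection{Positive definite weights}

By a \emph{weight} we mean a trigonometric polynomial $w$ with $w\ge0$ and $\wh w\ge0$. For $j\in\bbZ_+^d$, let $\Pi_j=\{n:\abs{n_k}\le2^{j_k}\text{ for all }k\}$, let $P_j$ be the Fourier projection onto $\Pi_j$, and put $\mass_j(w)=\sum_{n\in\Pi_j}\wh w(n)$. A \emph{system} $\mathbf w=(w_j)_{j\in\bbZ_+^d}$ is a family of weights, finitely many of them non-zero, such that $w_j$ has spectrum in $\Pi_j$. Set
$$
[\mathbf w]=\sup_{i\in\bbZ_+^d}\sum_{j\ge i}\mass_i(w_j),
\qquad
K(\mathbf w)=\sup_{\norm f_2=1}\sum_j\int w_j\abs{P_jf}^2 .
$$

\begin{theorem}\label{thm.emb}
Every system satisfies $K(\mathbf w)\le C(d)[\mathbf w]$.
\end{theorem}

Here $[\mathbf w]$ is a testing constant on rectangles centred at the origin. The quantity $K(\mathbf w)$ controls the Carleson condition on all sets; see \eqref{c2}.

\section{Reduction to a single level}\label{sec.red}

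\subsection{Elementary estimates}

Write $g\prec h$ if $\abs{\wh g}\le\wh h$. This relation is preserved by products, and it implies $\abs{\int g}\le\int h$. Let $\kappa_i$ be the Fej\'er kernel with
$$
\wh\kappa_i(n)=\prod_k\bigl(1-\abs{n_k}/\max(1,2^{i_k-1})\bigr)_+ .
$$
It satisfies $\kappa_i(x)\gtrsim2^{\abs i}$ if $\abs{x_k}\le2^{-i_k}$ for all $k$. For a weight $w$ and any $m$, we have $\sum_n\wh\kappa_i(n-m)\wh w(n)\le\int\kappa_iw\le\mass_i(w)$. Consequently,
\begin{equation}
E_iw\lesssim\kappa_i*w\le\mass_i(w),\qquad \mass_{i+1}(w)\lesssim\mass_i(w).
\label{c1}
\end{equation}

\begin{lemma}\label{lma.l1}
For every system and every $i\ge0$,
$$
\sum_{0\le a\le i}\ \sum_{j\ge i}\norm{D_aw_j}_\infty\lesssim[\mathbf w].
$$
\end{lemma}

\begin{proof}
In one variable, $\norm{D_re^{2\pi\mathrm inx}}_\infty\lesssim\min(\abs n2^{-r},2^r/\abs n)$. Hence the sum over $a$ is at most $C\sum_{s\ge0}2^{-\abs s}\mass_{i+s}(w_j)$. We have $\mass_{i+s}(w_j)=\mass_{(i+s)\wedge j}(w_j)$, so
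$\sum_{j\ge i}\mass_{i+s}(w_j)\le[\mathbf w]\prod_k(s_k+1)$. It remains to sum over $s$.
\end{proof}

The next lemma is the duality argument of Chang and R.~Fefferman \cite{CF}. Given functions $g_j$, let $g_j^\sharp(x)$ be the supremum of $\abs{g_j}$ over the rectangle of shape $j+1$ that contains $x$.

\begin{lemma}\label{lma.dual}
Let $\mathbf w$ be a system and let $0\le v_j\prec w_j$. Then, for every measurable set $\Omega$,
\begin{equation}
\sum_j\ \sum_{R\subset\Omega\text{ of shape }j+1}\int_Rv_j\lesssim K(\mathbf w)\abs\Omega .
\label{c2}
\end{equation}
Moreover,
\begin{equation}
\sum_j\int v_j^{1/2}\abs{g_j}\lesssim K(\mathbf w)^{1/2}\Bigl\|\Bigl(\sum_j(g_j^\sharp)^2\Bigr)^{1/2}\Bigr\|_1 .
\label{c3}
\end{equation}
\end{lemma}

\begin{proof}
On the rectangles in \eqref{c2} we have $\kappa_j*\one_\Omega\gtrsim1$. Also $\kappa_j*\one_\Omega\prec P_jf$, where $\wh f=\abs{\wh\one_\Omega}$. This gives \eqref{c2}.

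Let $S$ be the square function in \eqref{c3}. Assign each rectangle $R$ of shape $j+1$ on which $g_j^\sharp>0$ to the largest $r\in\bbZ$ such that $S>2^r$ on more than half of $R$. The rectangles assigned to $r$ cover a set of measure $\lesssim\abs{\{S>2^r\}}$. For these rectangles, $\sum\int_R(g_j^\sharp)^2\lesssim4^r\abs{\{S>2^r\}}$. Apply the Cauchy--Schwarz inequality and \eqref{c2} for each $r$, and sum.
\end{proof}

Let $\Delta_j=\{n:2^{j_k-1}<\abs{n_k}\le2^{j_k}\text{ for all }k\}$. For a polynomial $\phi$ with $\wh\phi\ge0$, let $\phi_j$ be its part with spectrum in $\Delta_j$. Split $\phi_j$ into $2^d$ parts according to the signs of the $n_k$, and let $w_j^\phi$ be the sum of their squared moduli. Then $\mathbf w^\phi$ is a system, $\abs{\phi_j}^2\le2^dw_j^\phi$, and
\begin{equation}
\sum_{j\ge i}\mass_i(w^\phi_j)\lesssim\sum_I\Bigl(\sum_{j\ge i}\ \sum_{n\in I\cap\Delta_j}\wh\phi(n)\Bigr)^2 .
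\label{c4}
\end{equation}
Here $I$ runs over any partition of $\bbZ^d$ into translates of a box with sides comparable to $2^{i_k}$.

\begin{proof}[Proof of Theorem~\ref{thm.main}, given Theorem~\ref{thm.emb}]
We may assume that $\lambda$ is finitely supported and that $f$ is a polynomial. Define $\phi$ and $g$, with spectra in $\bbN^d$, by $\wh\phi(n+1)=\lambda(n)$ and $\wh g(n+1)=\wh f(n)$. Taking boxes with sides $\max(1,2^{i_k-1})$ in \eqref{c4}, we get $[\mathbf w^\phi]\lesssim[\lambda]^2$.

Let $g_j$ be smooth product Littlewood--Paley pieces of $g$, with multipliers equal to $1$ on $\Delta_j$. The left side of \eqref{a1} equals $\sum_j\int g_j\overline{\psi_j}$ for some $\psi_j\prec\phi_j$. Apply \eqref{c3} with $v_j=\abs{\psi_j}^2$. By Peetre's inequality $g_j^\sharp\lesssim(M\abs{g_j}^{1/2})^2$ and the boundedness of $M$ on $L^2(\ell^4)$, the norm in \eqref{c3} is $\lesssim\norm{(\sum\abs{g_j}^2)^{1/2}}_1$. This is $\lesssim\norm f_1$ by the Littlewood--Paley inequality for $H^1(\bbD^d)$; see \cite{GS,CF}.
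\end{proof}

\subsection{A priori bounds}

The rest of the paper proves Theorem~\ref{thm.emb} by induction on $d$. For $d=0$ a system is a single number and there is nothing to prove. Assume the theorem in dimension $d-1$.

Fix $j^0\in\bbZ_+^d$. Let $\mathcal W$ be the class of systems with $[\mathbf w]\le1$ and $w_j=0$ unless $j\le j^0$. For $\mathbf w\in\mathcal W$ and a given grid, put
$$
F=\sum_jw_j,\qquad w_j^\flat=E_{j+1}w_j,\qquad F^\flat=\sum_jw_j^\flat .
$$
Let $K=\sup_{\mathcal W}K(\mathbf w)$ and $J=\sup_{\mathcal W}\norm F_2$. Both are finite, because $w_j\le1$. Clearly $K\ge1$. We must bound $K$ independently of $j^0$.

\begin{lemma}\label{lma.ap}
Let $\mathbf w\in\mathcal W$. Then:
\begin{enumerate}
\item[(a)] $\norm{F^\flat}_p\lesssim K^{1-1/p}$ for $1<p<\infty$, and $\norm F_p\lesssim K^{1-1/p}$ for even integers $p$;
\item[(b)] $[\mathbf w^F]\lesssim J^2\lesssim K$;
\item[(c)] $K\lesssim1+J^2$.
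\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $\int F\le1$. For $g\ge0$, H\"older's inequality and \eqref{c2} give
$$
\int F^\flat g\le\Bigl(\sum_j\int w_j(E_{j+1}g)^{p'}\Bigr)^{1/p'}\lesssim K^{1/p'}\norm{Mg}_{p'} .
$$
The average of $E_{j+1}$ over all grids is a Fourier multiplier that is $\gtrsim1$ on $\Pi_j$. So $F\prec C\overline F$, where $\overline F$ is the average of $F^\flat$. This gives the second bound.

(b) Fix $i$. For $j\ge i$, let $\tilde w_{j-i}$ be the push-forward of $w_j\kappa_{i+1}$ under the map $x\mapsto(2^{i_k}x_k)_k$. Its Fourier coefficient at $r$ is
$$
\sum_n\wh\kappa_{i+1}\bigl((2^{i_k}r_k)_k-n\bigr)\wh w_j(n).
$$
By \eqref{c1}, a fixed multiple of $\tilde{\mathbf w}$ belongs to $\mathcal W$. Hence $\norm{\sum_j\tilde w_{j-i}}_2^2\lesssim J^2$. This norm controls the right side of \eqref{c4} for $\phi=F$, since only the $w_j$ with $j\ge i$ contribute there. The bound $J^2\lesssim K$ is contained in (a).

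(c) We may assume that $\wh f\ge0$ and $\norm f_2=1$. For $r\in\bbZ$, let $\langle r\rangle$ be the least $u\ge0$ with $\abs r\le2^u$. After splitting $f$ into $3^d$ parts, we may assume that each $\langle n_k\rangle$ has a fixed residue modulo $3$ on the spectrum of $f$. We have to estimate the sum of non-negative terms
$$
\sum_j\sum_{m,n\in\Pi_j}\wh f(m)\wh f(n)\wh w_j(m-n).
$$

Consider first the terms with $\langle m_k\rangle=\langle n_k\rangle=u$ for given $k$ and $u$. Let primes denote the remaining coordinates. The weights with coefficients
$$
\wh w'_{j'}(n')=\sum_{j_k\ge u}\sum_r\wh\kappa_{u+3}(r)\wh w_j(r,n')
$$
form a system in dimension $d-1$ with $[\mathbf w']\lesssim1$. Apply the Cauchy--Schwarz inequality in the $k$th coordinate and then the induction hypothesis. These terms contribute $\lesssim\sum_{\langle n_k\rangle=u}\wh f(n)^2$, and the total over $k$ and $u$ is $O(1)$.

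In the remaining terms, $\langle m_k\rangle$ and $\langle n_k\rangle$ differ by at least $3$ for every $k$. Let $u_k$ be the larger of the two, and fix the set $Y=\{k:\langle m_k\rangle=u_k\}$. Let $f_{Y,u}$ be the part of $f$ with $\langle n_k\rangle=u_k$ for $k\in Y$. Let $g_{Y,u}$ be the part of $f_{Y,u}$ with $\langle n_k\rangle<u_k$ for $k\notin Y$. Since $m-n\in\Delta_v$ for some $v$ with $\norm{v-u}_\infty\le1$, the terms in question add up to at most
$$
\sum_u\sum_{\norm{v-u}_\infty\le1}\int\abs{F_v}\,\abs{g_{Y,u}g_{Y^c,u}} .
$$
Because of the gaps in the spectrum, $g_{Y,u}$ is the convolution of $f_{Y,u}$ with a smooth kernel of scale $u$. So its supremum over a rectangle of shape $v+1$ is $\lesssim Mf_{Y,u}$ at each point of that rectangle. The function $f_{Y,u}$ depends only on the $u_k$ with $k\in Y$. Therefore
$$
\Bigl\|\Bigl(\sum_u(Mf_{Y,u})^2(Mf_{Y^c,u})^2\Bigr)^{1/2}\Bigr\|_1\lesssim1 .
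$$
By \eqref{c3} and (b), we obtain $K\lesssim1+(KJ^2)^{1/2}$, which implies (c).
\end{proof}

\subsection{The main estimate}

The blocks $F_a$, $a\in\bbZ_+^d$, are real, and $\abs{F_a}\le\sum_{j\ge a}\mass_a(w_j)\le1$. For $\theta=\frac12,\frac14,\dots$, put
$$
B_a=\{\theta<\abs{D_aF_a}\le2\theta\},\qquad G_a=\one_{B_a}D_aF_a,\qquad G=\sum_aG_a .
$$
The set $B_a$ is $a$-measurable, and $G_a=D_aG_a$.

\begin{theorem}\label{thm.level}
For every $\mathbf w\in\mathcal W$, every grid and every $\theta$,
$$
\Bigl|\int F^\flat G\Bigr|\lesssim K(\theta/K)^c .
$$
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm.emb}, given Theorem~\ref{thm.level}]
Summation over $\theta$ gives
$$
\sum_a\sum_{j\ge a}\int w_jD_aF_a\lesssim K^{1-c}.
$$
Average this over all grids. The average of $D_a$ is the Fourier multiplier $\prod_ky_k^{-2}\sin^4y_k$, where $y_k=\pi n_k2^{-a_k-1}$. It is $\gtrsim1$ on $\Delta_a$, so $\sum_a\norm{F_a}_2^2\lesssim K^{1-c}$.

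The remaining frequencies of $F$ lie on the hyperplanes $n_k=0$. The function $\int F\,dx_k$ is the sum of a system in dimension $d-1$ with $[\,\cdot\,]\le1$. Its $L^2$ norm is $O(1)$ by the induction hypothesis and Lemma~\ref{lma.ap}(a). Thus $J^2\lesssim K^{1-c}$. Now Lemma~\ref{lma.ap}(c) gives $K\lesssim K^{1-c}$, and so $K\lesssim1$.
\end{proof}

\section{Structure of the level sets}\label{sec.str}

\subsection{Conventions}

From now on the system, the grid and $\theta$ are fixed. Put
$$
t=\theta/K\le\tfrac12,\qquad \ell=\lceil C_*\log_2^{18}(1/t)\rceil ,
$$
where $C_*=C_*(d)$ is sufficiently large. We use the abbreviations
$$
\Lambda=2^{C\ell},\qquad\Lambda_s=2^{C\ell}(s+1)^C,\qquad\eps=2^{-c\ell^2}.
$$
The constants $C$, $c$ in them may change from line to line and do not depend on $C_*$. Thus fixed powers of $K$ and $1/\theta$ are absorbed by $\Lambda$, and $\Lambda\eps$ may be replaced by $\eps$.

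Let $\Phi_a=\kappa_a*F_a^2$. This is a weight with $\Phi_a\le1$, and $\Phi_a\gtrsim\theta^2$ on $B_a$. Since $\sum_a\Phi_a\prec F^2$, Lemma~\ref{lma.ap}(a) gives
\begin{equation}
\theta^2\Bigl\|\sum_a\one_{B_a}\Bigr\|_p\lesssim\Bigl\|\sum_a\Phi_a\Bigr\|_p\lesssim K^{2-1/p},\qquad p\in\bbN .
\label{d1}
\end{equation}
By \eqref{c1} and Lemma~\ref{lma.ap}(b), for every shape $v$,
\begin{equation}
\sum_{a\ge v}\norm{E_v\one_{B_a}}_\infty\lesssim\theta^{-2}[\mathbf w^F]\le\Lambda .
\label{d2}
\end{equation}

\subsection{Pieces}

Let $X[v]$ denote the union of the rectangles of shape $v$ that meet a set $X$.

\begin{lemma}\label{lma.piece}
Up to a set of measure at most $t\int\Phi_a$, the set $B_a$ is a disjoint union of at most $\Lambda$ sets $X^\circ$, each of them $a$-measurable. For each $X^\circ$ there is a positive function $\mu=2^\varphi$ on $\{v:-1\le v_k\le a_k\}$ with the following properties.
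\begin{enumerate}
\item[(a)] $\Lambda^{-1}\mu(v)\le\norm{E_v\one_{X^\circ}}_\infty\le\Lambda\mu(v)$ and $\abs{X^\circ[v]}\le\Lambda\abs{X^\circ}/\mu(v)$.
\item[(b)] $\varphi(v)+\varphi(v')\le\varphi(v\vee v')+\varphi(v\wedge v')+O(\ell)$.
\item[(c)] There are subspaces $L(v)\subset\bbR^\rho$, where $\rho^3\le\ell$, which decrease as $v$ increases, such that $\varphi(v)=\varphi_{L(v)}(v)+O(\ell)$. Here
$$
\varphi_L(v)=\min_{Y\subset\{1,\dots,d\}}\Bigl(c_{L,Y}+\sum_{k\in Y}v_k\Bigr),\qquad c_{L,Y}\in\bbR\cup\{+\infty\}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
We remove pieces one at a time. Suppose that the remaining set $X$ has $\abs X>t\int\Phi_a$. Since $\wh\Phi_a\ge0$ and $\sum\wh\Phi_a\le1$,
$$
\theta^4\abs X^2\lesssim\Bigl(\int_X\Phi_a\Bigr)^2\le\sum_n\wh\Phi_a\abs{\wh\one_X}^2\le\Bigl(\int\Phi_a\Bigr)^{1/2}\Bigl(\sum_n\abs{\wh\one_X}^4\Bigr)^{1/2}.
$$
So $\sum\abs{\wh\one_X}^4\gtrsim t^9\abs X^3$. Identify the rectangles of shape $a$ with the group $\prod_k\bbZ/2^{a_k}\bbZ$, and $X$ with a subset $A$ of it. The last sum is at most $2^{-3\abs a}$ times the number of additive quadruples in $A$. Hence that number is $\gtrsim t^9(\#A)^3$.

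By the Balog--Szemer\'edi--Gowers theorem \cite{TV}, there is $A'\subset A$ with $\#A'\ge t^C\#A$ and $\#(A'+A')\le t^{-C}\#A'$. By \cite[Theorem~1.1]{Sa}, the set $2A'-2A'$ contains a proper coset progression
$$
\mathcal M=H+\{n_1x_1+\dots+n_rx_r:\abs{n_i}\le N_i\}
$$
with $r\lesssim\log^6(1/t)$ and $\#\mathcal M\ge\exp(-C\log^7(1/t))\#A'$. Here $H$ is a subgroup, and ``proper'' means that all the indicated sums are distinct. By Pl\"unnecke's inequality, $\#(A'-\mathcal M)\le t^{-C}\#A'$. So some translate $x+\mathcal M$ contains at least $t^C\#\mathcal M$ points of $A'$. These points form $X^\circ$. We have $\abs{X^\circ}\ge\Lambda^{-1}\abs{B_a}$, so the process stops after at most $\Lambda$ steps.

Put $\rho=r+d$. Lift $x_1,\dots,x_r$ to $\bbZ^d$, and add a basis of the preimage of $H$ in $\bbZ^d$. These vectors define a linear map $\pi:\bbR^\rho\to\bbR^d$. It maps the integer points with $\abs{n_i}\le N_i$ for $i\le r$ bijectively onto the preimage of $\mathcal M$. Consider the symmetric convex bodies
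$$
\mathcal K_v=\{n\in\bbR^\rho:\abs{n_i}\le N_i\ (i\le r),\ \abs{\pi_k(n)}\le2^{a_k-v_k}\ (k\le d)\}.
$$
Let $\nu(v)=\#(\mathcal K_v\cap\bbZ^\rho)$, let $L(v)$ be the span of $\mathcal K_v\cap\bbZ^\rho$, and put $\mu(v)=2^{\abs v-\abs a}\nu(v)$. A covering argument shows that any translate of $3\mathcal K_v$ contains at most $C^\rho\nu(v)$ integer points.

(a) A rectangle of shape $v$ contains at most $C^\rho\nu(v)$ points of $x+\mathcal M$. This gives the upper bound for $E_v\one_{X^\circ}$. Next choose one point of $X^\circ$ in each rectangle of $X^\circ[v]$, and write it as $x+\pi(n)$ with $n\in\mathcal K_0\cap\bbZ^\rho$. The sets $n+\mathcal K_v$ lie in $3\mathcal K_0$ and have bounded overlap, while $\nu(0)\le3^d\#\mathcal M$. So there are at most $C^\rho\#\mathcal M/\nu(v)$ such rectangles. This bounds $\abs{X^\circ[v]}$, and the lower bound for $\norm{E_v\one_{X^\circ}}_\infty$ follows.

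(b) Addition maps $\mathcal K_v\times\mathcal K_{v'}$ into $2\mathcal K_{v\wedge v'}$. On each fibre, the first component lies in a translate of $2\mathcal K_{v\vee v'}$. Hence $\nu(v)\nu(v')\le C^\rho\nu(v\wedge v')\nu(v\vee v')$.

(c) If the lattice points of a symmetric convex body span the space, then their number equals the normalized volume of the body up to a factor $\rho^{O(\rho)}$; see \cite[Chapter~3]{TV}. Apply this to $\mathcal K_v\cap L$, where $L=L(v)$. Up to a similar factor, the volume is the inverse square root of the determinant on $L$ of the quadratic form
$$
\sum_{i\le r}N_i^{-2}n_i^2+\sum_k4^{v_k-a_k}\pi_k(n)^2 .
$$
By the Cauchy--Binet formula, this determinant is a linear combination of the products $\prod_{k\in Y}4^{v_k}$. The coefficients are non-negative and do not depend on $v$ once $L$ is fixed. Replacing the sum by its largest term gives (c).
\end{proof}

By (a), we have $\varphi(v)\le\varphi(v')+O(\ell)$ for $v\le v'$. If $p\le q$, then (b), applied to $u\wedge q$ and $p$, gives
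$\varphi(u\wedge q)-\varphi(u\wedge p)\le\varphi(q)-\varphi(p)+O(\ell)$. Using this $d$ times, we find that for $p^k\le q^k$,
\begin{equation}
\varphi\Bigl(\bigwedge_{k=1}^dq^k\Bigr)-\varphi\Bigl(\bigwedge_{k=1}^dp^k\Bigr)\le\sum_{k=1}^d\bigl(\varphi(q^k)-\varphi(p^k)\bigr)+O(\ell).
\label{d3}
\end{equation}

\subsection{Tiles and cells}

Fix a piece $X^\circ\subset B_a$. We now partition the set of shapes $v\le a$. Define the \emph{excess}
$$
e(v)=\max_{v\le v'\le a}\bigl(\varphi(v')-\varphi(v)-\tfrac12\norm{v'-v}_\infty\bigr)\ge0,
$$
and call $v$ \emph{regular} if $e(v)\le\ell^3$.

Write $b|_kr$ for the vector $b$ with its $k$th entry replaced by $r$. Let $\mathcal T$ be the smallest set of shapes that contains $a$ and has the following property: if $b\in\mathcal T$, $r<b_k$ and $L(b|_kr)\ne L(b|_k(r+1))$, then $b|_kr\in\mathcal T$. Each $b$ has at most $d\rho$ such successors, and $\dim L$ increases at each step. So $\#\mathcal T\le(d\rho+1)^{\rho+1}\le\Lambda$. For $b\in\mathcal T$, the form of $\varphi_{L(b)}$ shows that there are integers $b_k^*\in[-1,b_k]$ with
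\begin{equation}
\varphi_{L(b)}(b|_kr)=\varphi_{L(b)}(b)-(b_k^*-r)_++O(1),\qquad-1\le r\le b_k .
\label{d4}
\end{equation}

Cut the $k$th axis just after each of the points $b_k$, $b_k^*-1$ and $b_k^*-4\ell^3$, where $b\in\mathcal T$. The products of the resulting intervals are called \emph{tiles}. There are at most $\Lambda$ of them. For each tile choose a minimal $b\in\mathcal T$ that dominates it. Subdivide the tile into \emph{cells} by splitting into single points each side that lies below $b_k^*$. The \emph{depth} $s=\max_k(b_k^*-v_k)_+$ is constant on each cell.

A box of shapes $[p,q]$ is called \emph{flat} if it is a union of tiles and $\varphi(q)-\varphi(p)\le C_0\ell^3$, where $C_0=C_0(d)$ is a large constant. There are at most $\Lambda$ flat boxes.

\begin{lemma}\label{lma.cell}
\begin{enumerate}
\item[(a)] There are at most $\Lambda(s+1)^d$ cells of depth $s$. On each of them, $\varphi$ varies by $O(\ell)$ and $e\ge s/2-O(\ell)$.
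\item[(b)] A tile that contains a regular shape, or a cell of depth at most $\ell^2$, is flat.
\item[(c)] Let $\mathcal U$ be a set of shapes such that the join of any $d$ or fewer of them is regular. Then $\mathcal U$ is covered by at most $(\rho+1)^d$ disjoint flat boxes.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v$ lie in a tile, with associated $b\in\mathcal T$. An element of $\mathcal T$ that dominates $v$ dominates the whole tile. So the minimality of $b$ gives $L(b|_kv_k)=L(b)$ for all $k$. By \eqref{d3} and \eqref{d4}, for $v\le p\le q\le b$,
\begin{equation}
\varphi(q)-\varphi(p)\le\sum_k\bigl((b_k^*-p_k)_+-(b_k^*-q_k)_+\bigr)+O(\ell).
\label{d5}
\end{equation}
Thus $\varphi$ varies by $O(\ell)$ on a cell. Further, $\varphi(v\vee b^*)\ge\varphi(b)-O(\ell)$, whereas
$$
\varphi(v)\le\min_k\varphi(b|_kv_k)+O(\ell)\le\varphi(b)-s+O(\ell).
$$
Hence $e(v)\ge s/2-O(\ell)$. The number of cells is clear from the construction. This proves (a).

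In (b), the tile contains a shape of depth less than $4\ell^3$. By the choice of the cuts, the same is true of all its shapes, and \eqref{d5} applies.

For (c), we first claim that
\begin{equation}
v\le v',\quad L(v)=L(v'),\quad v\text{ regular}\quad\Rightarrow\quad\varphi(v')-\varphi(v)=O(\ell^3).
\label{d6}
\end{equation}
Put $L=L(v)$, $h=\varphi_L(v')-\varphi_L(v)$ and $v''_k=\min(v_k',v_k+\lceil h\rceil)$. Each of the affine functions defining $\varphi_L$ is at least $\varphi_L(v)+h$ at $v''$, and $L(v'')=L$. So $h/2\le e(v)+O(\ell)$, which proves \eqref{d6}.

Fix $k$. Let $r$ run over the right endpoints of those intervals of the $k$th axis that contain $u_k$ for some $u\in\mathcal U$. The shapes
$$
i^k(r)=\bigvee\{u\in\mathcal U:u_k\le r\}
$$
increase with $r$. They are regular, since each is a join of at most $d$ elements of $\mathcal U$. Split the values of $r$ into at most $\rho+1$ consecutive groups on which $L(i^k(r))$ is constant. For a group with endpoints $r^-\le r^+$, let $p^k$ be the lower corner of the tile of $i^k(r^-)$, and let $q^k$ be the upper corner of the tile of $i^k(r^+)$. By \eqref{d6} and the proof of (b), $\varphi(q^k)-\varphi(p^k)=O(\ell^3)$.

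Choose one group for each $k$, and put $p=(p^k_k)_k$ and $q=\bigwedge_kq^k$. The non-empty boxes $[p,q]$ obtained in this way are disjoint unions of tiles, and they cover $\mathcal U$. Since $p\ge\bigwedge_kp^k$, they are flat by \eqref{d3}.
\end{proof}

\subsection{Summation over the pieces}

Index all pieces of all the sets $B_a$ by $\alpha$, with $X_\alpha^\circ\subset B_{a(\alpha)}$. By the definition of the excess, Lemma~\ref{lma.piece}(a) and \eqref{d2}, for every $v$,
\begin{equation}
\sum_{\alpha:\,a(\alpha)\ge v}2^{e_\alpha(v)}\mu_\alpha(v)\le\sum_{v'\ge v}2^{-\norm{v'-v}_\infty/2}\sum_{\alpha:\,a(\alpha)\ge v'}\mu_\alpha(v')\le\Lambda .
\label{d7}
\end{equation}

Let $\mathcal Q_s$ be the set of pairs $\gamma=(\alpha,Q)$, where $Q$ is a cell of depth $s$ for the piece $\alpha$. We also include in $\mathcal Q_0$ all pairs in which $Q$ is a flat box. Write $Q=[p_\gamma,q_\gamma]$ and $\mu_\gamma=\mu_\alpha(p_\gamma)$.

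For every $s$ and every $\gamma=(\alpha,Q)\in\mathcal Q_s$, remove from $X_\alpha^\circ$ the set where
$$
E_{p_\gamma}\one_{X^\circ_\alpha}<2^{-C_1\ell}(s+1)^{-d-2}\mu_\gamma .
$$
Call the remaining set $X_\alpha$. If $C_1=C_1(d)$ is large, then Lemmas~\ref{lma.piece}(a) and~\ref{lma.cell}(a) give $\abs{X^\circ_\alpha\setminus X_\alpha}\le t\abs{X_\alpha^\circ}$. Put $\Omega_\gamma=X_\alpha[p_\gamma]$ and $\omega_\gamma=\mu_\gamma\one_{\Omega_\gamma}$. For $\gamma\in\mathcal Q_s$ we have
\begin{equation}
\mu_\gamma\abs{\Omega_\gamma}\le\Lambda\abs{X_\alpha},\qquad\omega_\gamma\le\Lambda_sE_{p_\gamma}\one_{X_\alpha^\circ}.
\label{d8}
\end{equation}
By \eqref{a3} and \eqref{d1}, it follows that for every fixed $r<\infty$,
\begin{equation}
\Bigl\|\sum_{\gamma\in\mathcal Q_s}\omega_\gamma\Bigr\|_r\le\Lambda_s .
\label{d9}
\end{equation}

From now on, $B_a$ denotes the union of the $X_\alpha$ with $a(\alpha)=a$, and $G_a$ is restricted to this set. By \eqref{d1}, the discarded part of $G$ has $L^2$ norm $\lesssim(tK)^{1/2}$. So $\int F^\flat G$ changes by $O(Kt^{1/2})$, which is admissible in Theorem~\ref{thm.level}. Put
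$$
\mathcal N=\sum_\alpha\one_{X_\alpha},\qquad V=\theta^2\mathcal N .
$$
Then $V\le\sum_aG_a^2\le4V$, and $\norm V_p\lesssim K^{2-1/p}$ for $p\in\bbN$.

The next lemma shows that the hypothesis of Lemma~\ref{lma.cell}(c) rarely fails.

\begin{lemma}\label{lma.join}
Let $y_v\ge0$ be $v$-measurable functions with $\sum_v\int y_v\le\Lambda$. Let $X_\alpha'$ be the subset of $X_\alpha$ where
$$
\sum y_{v^1}\cdots y_{v^r}\ge2^{-\ell^3/2}.
$$
The sum runs over $1\le r\le d$ and over all $v^1,\dots,v^r\le a(\alpha)$ whose join is not regular for $\alpha$. Then $\sum_\alpha\abs{X'_\alpha}\le\eps$.
\end{lemma}

\begin{proof}
Let $Z=\{\sum y_v>2^{\ell^2}\}$ and $\tilde Z=\{M\one_Z>1/2\}$. Then $\int_{\tilde Z}\mathcal N\le\eps$. Fix a tuple with join $i$, and let $y$ be the corresponding product. It is $i$-measurable. By \eqref{d7}, the pieces for which $i$ is not regular satisfy $\sum_\alpha E_i\one_{X_\alpha}\le\Lambda2^{-\ell^3}$. A rectangle that is not contained in $\tilde Z$ has at least half of its measure outside $Z$. So, summing over these pieces,
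$$
\sum_\alpha\int_{X_\alpha\setminus\tilde Z}y\le\Lambda2^{-\ell^3}\int_{\bbT^d\setminus Z}y .
$$
The sum of the right side over all tuples is at most $\Lambda2^{d\ell^2-\ell^3}$. Now apply Chebyshev's inequality.
\end{proof}

\section{A decomposition of the pieces}\label{sec.dec}

Here we split $\one_{X_\alpha}$ into a part with an integrable maximal function and a part that is negligible after summation over $\alpha$. We start with a maximal inequality for the second part. It uses the identity
\begin{equation}
1=\prod_{k\in I}(1-\chi_k)+\sum_{\varnothing\ne Y\subset I}(-1)^{\#Y+1}\prod_{k\in Y}\chi_k .
\label{e1}
\end{equation}

\begin{lemma}\label{lma.max}
Fix $s$, and let $\gamma=(\alpha,Q)$ run over the pairs in which $Q$ is a cell of depth $s$. Let $g_\gamma=\sum_{v\in Q}\chi_{\gamma,v}D_v\one_{X_\alpha}$, where the $\chi_{\gamma,v}$ are indicators of $v$-measurable sets. Assume that
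$$
\delta:=\sum_v\Bigl\|\sum_\gamma\abs{D_vg_\gamma}\Bigr\|_2^2\le1 .
$$
Order the pairs $\gamma$ in any way, and put $U_\gamma=\sum_{\gamma'\le\gamma}g_{\gamma'}$. Then $\norm{\max_\gamma\abs{U_\gamma}}_2\le\Lambda_s\delta^c$.
\end{lemma}

\begin{proof}
For $W\subset\{1,\dots,d\}$ put $H_W=(\sum_y\max_\gamma\abs{D^W_yU_\gamma}^2)^{1/2}$. We prove that $\norm{H_W}_2\le\Lambda_s\delta^c$ by downward induction on $W$. For the full set this is the hypothesis, and for $W=\varnothing$ it is the assertion. Write $\omega=\sum_\gamma\omega_\gamma$.

\emph{Step 1.} In the definition of $g_\gamma$, we may replace $\one_{X_\alpha}$ by $E_{q_\gamma+1}\one_{X_\alpha}\le\Lambda\mu_\gamma$. Hence
\begin{equation}
\norm{g_\gamma}_2^2\le\Lambda\mu_\gamma\abs{X_\alpha}.
\label{e2}
\end{equation}
For the same reason, $S_Wg_\gamma$ has normalized $L^6$ norm at most $\Lambda\mu_\gamma$ on each rectangle of shape $p_\gamma$. It vanishes outside $\Omega_\gamma$. So for $f\ge0$,
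$$
\int fH_W\le\sum_\gamma\int fS_Wg_\gamma\le\Lambda\int\omega\,\bigl(M(f^{6/5})\bigr)^{5/6}\le\Lambda_s\norm f_{4/3}.
$$
Thus $\norm{H_W}_4\le\Lambda_s$.

\emph{Step 2.} Partial sums $u_n$ of real numbers $x_n$ satisfy $\max u_n^2\le2\sum\abs{x_nu_n}$. By the Cauchy--Schwarz inequality and \eqref{e2},
\begin{equation}
\norm{H_W}_2^4\le\Lambda_s\sum_\gamma\sum_y\int\omega_\gamma\abs{D_y^WU_\gamma}^2 ,
\label{e3}
\end{equation}
where $y$ runs over the projection of $Q$ to the coordinates in $W$. Expand $D^W_yU_\gamma$ into the terms $D_vU_\gamma$. Split this sum by \eqref{e1}, with $I=W^c$ and with $\chi_k$ the indicator of the condition $v_k\ge(p_\gamma)_k$.

Consider the term corresponding to a non-empty set $Y$. On each rectangle of shape $p_\gamma$ we may use orthogonality in the variables from $Y$. So this term contributes to the sum in \eqref{e3} at most
$$
\int\omega H_{W\cup Y}^2\le\norm\omega_3\norm{H_{W\cup Y}}_3^2\le\Lambda_s\norm{H_{W\cup Y}}_2^{2/3},
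$$
by \eqref{d9} and Step~1.

The first term of \eqref{e1} involves only shapes $v\le a(\alpha)$. Group them according to the cells $Q'=[p',q']$ of $\alpha$. Apply the Cauchy--Schwarz inequality with the weights $(s'+1)^{d+2}$, where $s'$ is the depth of $Q'$. By Lemma~\ref{lma.cell}(a), the reciprocals of these weights add up to at most $\Lambda$, and each weight is at most $\Lambda2^{e_\alpha(v)}$ for $v\in Q'$. The sum over $v\in Q'$ is $(q'+1)$-measurable. By \eqref{d8}, $E_{q'+1}\omega_\gamma\le\Lambda_s\mu_\alpha(v)$ for $v\in Q'$. So, by orthogonality and \eqref{d7}, this term contributes at most
$$
\Lambda_s\sum_\gamma\sum_{v\le a(\alpha)}2^{e_\alpha(v)}\mu_\alpha(v)\norm{D_vU_\gamma}_2^2\le\Lambda_s\delta .
$$
This completes the induction.
\end{proof}

Let $\mathcal F$ be the set of pairs $\gamma=(\alpha,Q)$ in which $Q$ is a flat box.

\begin{lemma}\label{lma.dec}
There are functions $h_\gamma=\sum_{v\in Q}D_vh_\gamma$, $\gamma=(\alpha,Q)\in\mathcal F$, supported in $\Omega_\gamma$, such that
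\begin{equation}
\norm{h_\gamma}_2^2\le2^{O(\ell^3)}\mu_\gamma\abs{X_\alpha},\qquad\sum_{\gamma\in\mathcal F}\norm{h_\gamma^*}_1\lesssim\ell^CK\theta^{-2},
\label{e4}
\end{equation}
and, for each $k$,
\begin{equation}
\Bigl\|\sup_\tau\Bigl|\sum_{\alpha:\,a_k(\alpha)\le\tau}\Bigl(\one_{X_\alpha}-\sum_Qh_{(\alpha,Q)}\Bigr)\Bigr|\Bigr\|_2\le\eps .
\label{e5}
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: deep cells.} Put $\sigma_v=\sum_\alpha\abs{D_v\one_{X_\alpha}}$. Let $\sigma_{v,s}$ be the part of this sum over those $\alpha$ for which $v$ has depth $s$. For these $\alpha$, estimate \eqref{d7} and Lemma~\ref{lma.cell}(a) give $\sum\mu_\alpha(v)\le\Lambda2^{-s/2}$. By the Cauchy--Schwarz inequality and \eqref{e2},
$$
\sum_v\norm{\sigma_{v,s}}_2^2\le\Lambda_s2^{-s/2},\qquad\text{and hence}\qquad\sum_v\norm{\sigma_v}_2^2\le\Lambda .
$$
Expand $\one_{X_\alpha}=\sum_vD_v\one_{X_\alpha}$. By Lemma~\ref{lma.max}, summed over $s>\ell^2$, the cells of depth greater than $\ell^2$ contribute at most $\eps$ to \eqref{e5}. Call the other cells \emph{shallow}. Each piece has at most $\Lambda$ of them.

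\emph{Step 2: rectangles that are not shared.} For $\gamma=(\alpha,Q)$ with $Q$ shallow, let
$$
Z_\gamma=\Bigl\{x\in\Omega_\gamma:\sum_{v\in Q}\sigma_v(x)^2>4^{-\ell^2}\Bigr\}.
$$
A rectangle $R\subset\Omega_\gamma$ of shape $v\in Q$ is called \emph{shared} (for $\alpha$) if $\abs{R\setminus Z_\gamma}\le2^{-\ell^2}\abs R$. Summing over the rectangles that are not shared, we get
$$
\sum_{v\in Q}\sum_R\int_R\sigma_v^2\le2^{\ell^2}\int_{\Omega_\gamma\setminus Z_\gamma}\sum_{v\in Q}\sigma_v^2\le2^{-\ell^2}\abs{\Omega_\gamma}.
$$
Let $g_\gamma$ be the part of $\sum_{v\in Q}D_v\one_{X_\alpha}$ carried by these rectangles. By \eqref{e2} and \eqref{d8},
$$
\sum_v\Bigl\|\sum_\gamma\abs{D_vg_\gamma}\Bigr\|_2^2\le\sum_{\gamma,v}\int\abs{D_vg_\gamma}\sigma_v\le\sum_\gamma\norm{g_\gamma}_2\bigl(2^{-\ell^2}\abs{\Omega_\gamma}\bigr)^{1/2}\le\eps .
$$
By Lemma~\ref{lma.max}, these terms also contribute at most $\eps$ to \eqref{e5}.

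\emph{Step 3: shared rectangles.} Call $x\in X_\alpha$ \emph{exceptional} in either of two cases:
\begin{itemize}
\item for some shallow $\gamma=(\alpha,Q)$, the point $x$ lies in a shared rectangle with shape in $Q$, but not in $Z_\gamma$;
\item $x$ lies in the set $X_\alpha'$ of Lemma~\ref{lma.join}, taken with $y_v=\sigma_v^2$.
\end{itemize}
For fixed $\gamma$, the first case defines a $q_\gamma$-measurable set, of measure at most $\eps\abs{\Omega_\gamma}$ by \eqref{a5}. This set meets $X_\alpha$ in measure at most $\Lambda\mu_\gamma\eps\abs{\Omega_\gamma}\le\eps\abs{X_\alpha}$. So the measures of the exceptional sets, summed over $\alpha$, total at most $\eps$.

Let $x\in X_\alpha$ be non-exceptional. In each shallow cell $Q$ with $x\in Z_{(\alpha,Q)}$, choose independently a random shape $v$, with probability proportional to $\sigma_v(x)^2$. The expected number of sets of at most $d$ chosen shapes whose join is not regular is at most $4^{d\ell^2}2^{-\ell^3/2}<1$. So for some choice Lemma~\ref{lma.cell}(c) applies. Flat boxes are unions of tiles. We thus obtain a family $\mathcal F_\alpha(x)$ of at most $(\rho+1)^d$ disjoint flat boxes that contains the shapes of all shared rectangles through $x$.

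For exceptional $x$, let $\mathcal F_\alpha(x)$ be the family of all flat tiles. It has the same covering property, by Lemma~\ref{lma.cell}(b).

For $\gamma=(\alpha,Q)\in\mathcal F$, put $X_\gamma=\{x\in X_\alpha:Q\in\mathcal F_\alpha(x)\}$ and
$$
h_\gamma=\sum_{v\in Q}\chi_{\alpha,v}D_v\one_{X_\gamma},
$$
where $\chi_{\alpha,v}$ is the indicator of the union of the shared rectangles of shape $v$. On such a rectangle, $\sum_{Q\ni v}\one_{X_{(\alpha,Q)}}=\one_{X_\alpha}$. Hence $\sum_Qh_{(\alpha,Q)}$ is exactly the part of $\one_{X_\alpha}$ left over from Steps 1 and 2. This proves \eqref{e5}.

We have $E_{q_\gamma+1}\one_{X_\gamma}\le2^{O(\ell^3)}\mu_\gamma$, which gives the first bound in \eqref{e4}. The function $h_\gamma^*$ is supported in $\Omega_\gamma$. Use H\"older's inequality and \eqref{a4} with the exponent $r=1+\ell^{-3}$:
$$
\norm{h_\gamma^*}_1\lesssim\ell^C\bigl(2^{O(\ell^3)}\abs{X_\alpha}\bigr)^{1-1/r}\abs{X_\gamma}^{1/r}\lesssim\ell^C\bigl(\abs{X_\gamma}+2^{-\ell^3}\abs{X_\alpha}\bigr).
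$$
Finally, $\sum_\gamma\abs{X_\gamma}\le(\rho+1)^d\int\mathcal N+\Lambda\eps$ and $\int\mathcal N\lesssim K\theta^{-2}$. The second bound in \eqref{e4} follows.
\end{proof}

\section{Partial sums of $G$}\label{sec.sum}

We show next that any one-parameter family of partial sums of $G$ is controlled by its square function, simultaneously for all values of the parameter. For a single sum this is a well-known fact.

\begin{lemma}\label{lma.gauss}
Let $Y\ne\varnothing$. Let $f$ be a finite sum of terms $D_vf$, with $v\ge0$ and $v_k\ge p_k$ for $k\in Y$. Then for every rectangle $R$ of shape $p$, all $r>0$ and all $A\ge1$,
$$
\abs{\{x\in R:\abs f>r,\ S_Yf\le rA^{-d}\}}\le2d\,e^{-A^2/2}\abs R .
$$
\end{lemma}

\begin{proof}
Consider a dyadic martingale with values in a Hilbert space, starting from zero. The probability that its norm exceeds $r$ while its square function is at most $r/A$ is at most $2e^{-A^2/2}$. This follows from \cite[Section~3]{Pin} by stopping, since the norms of the increments are predictable. Pass from $\abs f=S_\varnothing f$ to $S_Yf$ by adding one coordinate at a time. On the set in question, one of these steps crosses from above $rA^{-i}$ to at most $rA^{-i-1}$, where $i$ is the number of earlier steps. Apply the one-dimensional estimate to that step, with the other variables fixed.
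\end{proof}

\begin{lemma}\label{lma.sums}
Let $\beta$ run over a finite set. Let $\Omega_\beta$ be $p_\beta$-measurable sets with $\norm{\sum_\beta\one_{\Omega_\beta}}_2\le2^{\ell^5}$. For each $a$, let $\Theta_a$ be a set of at most $\Lambda$ integers. For $\tau\in\bbZ$, let $B_a^{\beta,\tau}\subset B_a\cap\Omega_\beta$ be $a$-measurable sets such that
\begin{itemize}
\item $B_a^{\beta,\tau}$ is empty unless $a\ge p_\beta$ and $\tau\ge0$;
\item $B_a^{\beta,\tau}=B_a^{\beta,\tau-1}$ for $\tau\notin\Theta_a$.
\end{itemize}
Put $G_a^{\beta,\tau}=\one_{B_a^{\beta,\tau}}G_a$. Then, outside a set of measure at most $\eps$,
\begin{equation}
\Bigl|\sum_aG_a^{\beta,\tau}\Bigr|\le\ell^C\Bigl(\sum_a\abs{G_a^{\beta,\tau}}^2\Bigr)^{1/2}\qquad\text{for all }\beta,\tau .
\label{f1}
\end{equation}
\end{lemma}

\begin{proof}
A \emph{slice} is a set of shapes obtained by fixing some of the coordinates; the other coordinates are \emph{free}. We prove \eqref{f1} for sums over any slice $\Sigma$.

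\emph{Step 1: the exceptional set.} Say that $f$ is \emph{$Y$-large} at a point if, at that point,
$$
2\theta+2\ell^{3d}S_Yf<\abs f\le2^{\ell^2}.
$$
Apply Lemma~\ref{lma.gauss} with $A=\ell^3$ and with $O(\ell^2)$ dyadic values of $r$. Under its hypotheses, $f$ is $Y$-large on a proportion at most $2^{-\ell^6/2}$ of $R$.

Take any $\alpha$ and $\beta$ with $a(\alpha)\ge p_\beta$, any $\tau\in\Theta_{a(\alpha)}$, and any slice $\Sigma\ni a(\alpha)$. We discard two kinds of subsets of $X_\alpha\cap\Omega_\beta$.

(I) Let $Y$ be a non-empty set of free coordinates. Let $f$ be the sum of the $G_v^{\beta,\tau}$ over those $v\in\Sigma$ with $v_k>a_k(\alpha)$ for all $k\in Y$. Discard the points where $f$ is $Y$-large. Since $X_\alpha\cap\Omega_\beta$ is $a(\alpha)$-measurable, their measure is at most $2^{-\ell^6/2}\abs{X_\alpha\cap\Omega_\beta}$.

(II) Let $\gamma=(\alpha,Q)\in\mathcal F$, and let $f$ be the sum of the $G_v^{\beta,\tau}$ over $v\in\Sigma\cap Q$. Discard the points where $f$ is $\{1,\dots,d\}$-large. Here $f$ involves only shapes between $p_\gamma\vee p_\beta$ and $q_\gamma$. So it is large on a $(q_\gamma+1)$-measurable subset of $\Omega_\gamma\cap\Omega_\beta$ of relative measure at most $2^{-\ell^6/2}$. This subset meets $X_\alpha$ in measure at most $2^{O(\ell^3)-\ell^6/2}\int_{\Omega_\beta}\omega_\gamma$.

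By \eqref{d1} and \eqref{d9}, the total discarded measure is at most $2^{O(\ell^5)-\ell^6/2}$. We also discard $\{\mathcal N>2^{\ell^2}\}$, and the sets $X_\alpha'$ of Lemma~\ref{lma.join} for $y_v=\one_{B_v}$. Altogether we have removed measure at most $\eps$. At the remaining points, all the sums under consideration are bounded by $2^{\ell^2}$.

\emph{Step 2: induction on the number of free coordinates.} If there are none, the assertion is trivial. Fix a remaining point $x$, a slice $\Sigma$, and $\beta$, $\tau$ for which some term is non-zero at $x$. Consider the shapes $a\in\Sigma$ with $a\ge p_\beta$ and $x\in B_a$. Decrease $\tau$ to the nearest point of the union of their sets $\Theta_a$. This changes no term at $x$. So we may assume that there is a piece $\alpha$ with
$$
x\in X_\alpha\cap\Omega_\beta,\qquad a(\alpha)\in\Sigma,\qquad a(\alpha)\ge p_\beta,\qquad\tau\in\Theta_{a(\alpha)} .
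$$

Let $S=(\sum_{v\in\Sigma}\abs{G_v^{\beta,\tau}(x)}^2)^{1/2}$, so that $S\ge\theta$. Split the sum over $v\in\Sigma$ by \eqref{e1}, where $I$ is the set of free coordinates and $\chi_k$ is the indicator of the condition $v_k>a_k(\alpha)$.

A term with $Y\ne\varnothing$ is a function $f$ from (I). Each $D_y^Yf$ is a sum over a slice with fewer free coordinates. By the induction hypothesis, $S_Yf(x)\le\ell^CS$. Hence $\abs{f(x)}\le\ell^CS$.

The first term is the sum over $v\le a(\alpha)$. Since $x\notin X'_\alpha$, Lemma~\ref{lma.cell}(c) applies to $\{v\le a(\alpha):x\in B_v\}$. So at $x$ this term is a sum of at most $(\rho+1)^d$ functions from (II). Each of them is bounded by $\ell^CS$.
\end{proof}

\section{Proof of the main estimate}\label{sec.end}

We have
\begin{equation}
\int F^\flat G=\sum_{a\le j}\int w_j^\flat G_a .
\label{g1}
\end{equation}
For each $a$ we will choose an $a$-measurable corner $T(a)\ge a$, in such a way that few different corners occur at a typical point. The terms with $j\ge T(a)$ are then estimated by Lemma~\ref{lma.l1}, and the others by Lemma~\ref{lma.sums}.

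\subsection{Choice of the corners}

Put
$$
\eta=t^{6^{-d}},\qquad\eta_k=\eta^{6^{k-1}}\ge t,\qquad k=1,\dots,d .
$$
Fix $k$. The \emph{position} of $\gamma=(\alpha,Q)\in\mathcal F$ is the number $a_k(\alpha)$. Let $u_\gamma^k$, $\gamma\in\mathcal F$, be independent random variables, uniform on $(0,1)$. Say that $\gamma$ is \emph{available} at $(a,x)$ in the coordinate $k$ if
$$
u^k_\gamma\le z^k_{\gamma,a}(x):=t^2\eta_k^{-1}\min\bigl(\abs{E_ah_\gamma(x)},\,2^{\ell^4}\mu_\gamma\bigr).
$$
In that case $a\ge p_\gamma$, $x\in\Omega_\gamma$ and $u_\gamma^k\le2^{\ell^4}\mu_\gamma$.

Order $\mathcal F$ by position, breaking ties in a fixed way. Let $\gamma_k(a,x)$ be the first available pair with position at least $a_k$, and let $T_k(a,x)$ be its position. If there is no such pair, put $T_k(a,x)=\infty$. These are $a$-measurable functions of $x$. Let $n_k(x)$ be the number of pairs that are available at $(a,x)$ for at least one $a$. Put
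$$
\Psi_k=\theta^2\sum_aG_a^2\sum_{\alpha:\ a_k\le a_k(\alpha)<T_k(a)}\one_{X_\alpha}.
$$

\begin{lemma}\label{lma.cut}
The numbers $u_\gamma^k$ can be fixed so that
$$
\int n_k\lesssim\frac{\ell^C}{K\eta_k},\qquad
\Bigl\|\sum_{\gamma:\ u^k_\gamma\le2^{\ell^4}\mu_\gamma}\one_{\Omega_\gamma}\Bigr\|_{2d}\le2^{O(\ell^4)},\qquad
\int\Psi_k\lesssim K^3\eta_k .
$$
\end{lemma}

\begin{proof}
By Markov's inequality, it suffices to prove each bound in expectation.

The expectation of $n_k$ is at most $t^2\eta_k^{-1}\sum_\gamma h_\gamma^*$, so the first bound follows from \eqref{e4}. At each point, the second sum consists of independent Bernoulli variables with total mean at most $2^{\ell^4}\sum_\gamma\omega_\gamma$. So the second bound follows from \eqref{d9}.

Since $G_a^2$ and $T_k(a)$ are $a$-measurable, we have $\int\Psi_k=\sum_a\int G_a^2A_a$, where
$$
A_a=\theta^2\sum_{\alpha:\ a_k\le a_k(\alpha)<T_k(a)}E_a\one_{X_\alpha}\le MV .
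$$
Let $U$ be the supremum in \eqref{e5}, and put $\xi=2MU+\sum_\gamma(h_\gamma^*-2^{\ell^4}\mu_\gamma)_+$. Each summand is at most $(h_\gamma^*)^2/(2^{\ell^4}\mu_\gamma)$. So $\norm\xi_1\le\eps$, by \eqref{e4} and \eqref{e5}. We have
$$
A_a\le K^2\eta_k\sum_\gamma z_{\gamma,a}^k+\xi ,
$$
where the sum runs over the pairs with position in $[a_k,T_k(a))$. For fixed $a$ and $x$, this is at most the sum of the success probabilities of independent trials preceding the first success. Its expectation is therefore at most $1$.

The set $\{\xi>t\}$ has measure at most $\eps$. It contributes at most $4\int_{\{\xi>t\}}V\,MV\le\eps$ to $\int\Psi_k$. The expected contribution of its complement is $\lesssim K^2\eta_k\int V\lesssim K^3\eta_k$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{thm.level}]
Let $Z=\bigcup_k\{n_k>\eta_k^{-2}\}$. By Lemma~\ref{lma.cut}, $\abs Z\lesssim\ell^C\eta/K$. Remove from each $G_a$ the rectangles of shape $a$ that have more than half of their measure in $Z$. The removed part of $G$ has squared $L^2$ norm
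$$
\lesssim\int_ZV\lesssim\abs Z^{1/2}K^{3/2}\lesssim\ell^C\eta^{1/2}K .
$$
Since $\norm{F^\flat}_2\lesssim K^{1/2}$, this changes \eqref{g1} by $O(\ell^CK\eta^{1/4})$. Let $\tilde B_a\subset B_a$ be the union of the surviving rectangles.

Split each integral in \eqref{g1} into the \emph{far} part, where $T(a,x)\le j$, and $d$ \emph{near} parts. The $k$th near part is the set where
$$
T_1(a,x)\le j_1,\quad\dots,\quad T_{k-1}(a,x)\le j_{k-1},\quad T_k(a,x)>j_k .
$$
For any $a$-measurable set $X$ and $j\ge a$, we have
\begin{equation}
\Bigl|\int_Xw_j^\flat G_a\Bigr|\le2\theta\abs X\,\norm{D_aw_j}_\infty .
\label{g2}
\end{equation}

\emph{The far part.} Each surviving rectangle has at least half of its measure outside $Z$. By \eqref{g2}, the far part is at most
$$
4\theta\int_{\bbT^d\setminus Z}\ \sum_a\ \sum_{j\ge T(a,x)}\norm{D_aw_j}_\infty\,dx .
$$
For $x\notin Z$, the corner $T(a,x)$ takes at most $\prod_k\eta_k^{-2}\le t^{-1/2}$ finite values. By Lemma~\ref{lma.l1}, each value contributes $O(1)$ to the integrand. So the far part is $\lesssim\theta t^{-1/2}=Kt^{1/2}$.

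\emph{The $k$th near part.} We first round $T_k$. For each $a$, let $N=\lceil t^{-2}\rceil$ and consider the quantiles
$$
\min\bigl\{r\le\infty:\abs{\{x\in\tilde B_a:T_k(a,x)\le r\}}>i\abs{\tilde B_a}/N\bigr\},\qquad0\le i<N .
$$
Let $T_k^-(a,x)$ be the largest quantile not exceeding $T_k(a,x)$. For every $\tau$, the set of $x\in\tilde B_a$ with $T_k^-\le\tau<T_k$ has measure at most $t^2\abs{B_a}$. By \eqref{g2} and Lemma~\ref{lma.l1}, replacing $T_k$ by $T_k^-$ changes the near part by $O(\theta t^2\int\mathcal N)=O(t)$.

Let $\beta=(\gamma^1,\dots,\gamma^{k-1})$ run over the tuples with $u^i_{\gamma^i}\le2^{\ell^4}\mu_{\gamma^i}$ for all $i$. Put $p_\beta=\bigvee_ip_{\gamma^i}$ and $\Omega_\beta=\bigcap_i\Omega_{\gamma^i}$. For $k=1$ there is one empty tuple, with $p_\beta=0$ and $\Omega_\beta=\bbT^d$. Define
$$
B_a^{\beta,\tau}=\{x\in\tilde B_a:\gamma_i(a,x)=\gamma^i\text{ for }i<k,\ \ a_k\le\tau<T_k^-(a,x)\}.
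$$
By Lemma~\ref{lma.cut}, the hypotheses of Lemma~\ref{lma.sums} hold, with $\Theta_a$ consisting of $a_k$ and the finite quantiles. The rounded near part equals
\begin{equation}
\sum_j\int w_j^\flat\sum_\beta\sum_aG_a^{\beta,j_k},
\label{g3}
\end{equation}
where $\beta$ is restricted to the tuples whose positions are at most $j_1,\dots,j_{k-1}$. We have dropped the restriction $a\le j$, because the other terms integrate to zero.

The exceptional set of Lemma~\ref{lma.sums} contributes at most $\eps$ to \eqref{g3}, since the total integrand is bounded by $F^\flat\mathcal N$. Let $n(x)$ be the number of tuples $(\gamma_i(a,x))_{i<k}$ that occur for shapes $a$ with $x\in\tilde B_a$. Ordering pairs of shapes by their $k$th coordinates, we see that for every $\tau$,
$$
\Bigl(\sum_\beta\sum_a\abs{G_a^{\beta,\tau}}^2\Bigr)^2\lesssim\Psi_k .
$$
By \eqref{f1} and the Cauchy--Schwarz inequality in $\beta$, the modulus of \eqref{g3} is therefore
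\begin{equation}
\lesssim\eps+\ell^C\int F^\flat n^{1/2}\Psi_k^{1/4}.
\label{g4}
\end{equation}

If $k=1$, then $n\le1$. The integral in \eqref{g4} is at most $\norm{F^\flat}_{4/3}\norm{\Psi_1}_1^{1/4}\lesssim K\eta^{1/4}$.

Let $k\ge2$. Let $O_\beta$ be the set of $x\notin Z$ at which every $\gamma^i$ is available, in the coordinate $i$, for some shape. A surviving rectangle with tuple $\beta$ has at least half of its measure in $O_\beta$. So $n\le4\sum_\beta(M\one_{O_\beta})^2$. Also $\sum_\beta\one_{O_\beta}\le n_1\cdots n_{k-1}\one_{\bbT^d\setminus Z}$. Since $M$ is bounded on $L^4(\ell^2)$,
$$
\norm n_2^2\lesssim\prod_{i<k}\eta_i^{-4}\int n_1\lesssim\frac{\ell^C}{K\eta}\prod_{i<k}\eta_i^{-4}\le\frac{\ell^C\eta}{K\eta_k}.
$$
The last inequality follows from the choice of the $\eta_i$. So the integral in \eqref{g4} is at most
$$
\norm{F^\flat}_2\norm n_2^{1/2}\norm{\Psi_k}_1^{1/4}\lesssim\ell^CK^{1/2}\Bigl(\frac\eta{K\eta_k}\Bigr)^{1/4}(K^3\eta_k)^{1/4}=\ell^CK\eta^{1/4}.
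$$

Collecting all the terms, we get $\abs{\int F^\flat G}\lesssim\ell^CK\eta^{1/4}$. Here $\eta$ is a fixed power of $t=\theta/K$, and $\ell\lesssim\log^{18}(1/t)$. So the right side is $\lesssim Kt^c$.
\end{proof}

\end{document}
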